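\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Conj}[subsection]{Conjecture}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\comb}{\mathrm{comb}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Analytic and combinatorial loop invariants]{Comparison of the analytic and the combinatorial loop invariants in Chern--Simons theory}
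\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Feynman integrals of Chern--Simons theory assign complex numbers $S_2,S_3,\ldots$ to a non-degenerate flat connection, not necessarily unitary, on a closed framed 3-manifold. We show that each of them equals a finite sum formed from a \v Cech cocycle. Consequently the $S_n$ lie in every field of definition of the connection and are Galois equivariant. For a closed hyperbolic manifold they lie in the invariant trace field. This proves the arithmeticity conjecture of Dimofte, Gukov, Lenells and Zagier for non-degenerate connections on closed manifolds. We also bound the denominators of the $S_n$ and prove that the Borel transform of the perturbation series has a positive radius of convergence.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The analytic loop invariants}
Let $M$ be a closed connected oriented 3-manifold with a framing $s:TM\to\RR^3$. Let $\g$ be a finite dimensional complex Lie algebra with a non-degenerate invariant symmetric bilinear form $b$. A homomorphism $\pi_1(M)\to\Aut(\g,b)$ defines a flat bundle $(E,\n)$ of Lie algebras. Throughout the paper we assume that $\n$ is \emph{non-degenerate}, that is,
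\begin{equation}\label{E:acyclic}
   H^\bullet(M,E)\ =\ 0 .
\end{equation}
Chern--Simons perturbation theory for the action $\hbar^{-1}\int_M\big(\frac12b(A,\n A)+\frac16b([A,A],A)\big)$ produces a formal expression
\[
   \exp\Big(\,\hbar^{-1}S_0\ +\ S_1\ +\ \sum_{n\ge1}\hbar^n\,S_{n+1}\,\Big).
\]
Here $S_0$ is the Chern--Simons invariant of $\n$, and $S_1$ is given by the logarithm of a complex valued analytic torsion. The coefficient $S_{n+1}$ is a sum of integrals over $M^{2n}$, indexed by connected trivalent graphs, of products of Green's kernels. The kernels depend on a Riemannian metric, and a multiple of the Chern--Simons invariant of the metric is subtracted to compensate. For unitary connections this construction is due to Axelrod and Singer \cite{AS1,AS2}. For complex groups the theory was set up by Bar-Natan and Witten \cite{BW}. Section~\ref{S:an} gives a definition which covers both. We call the resulting numbers the \emph{analytic loop invariants} and denote them by $S^\an_{n+1}$.

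\subsection{The arithmeticity conjecture}
Green's kernels are transcendental objects. Nevertheless, Dimofte, Gukov, Lenells and Zagier \cite{DGLZ} predicted that the loop invariants are algebraic. They also considered manifolds with torus boundary, at a physical level of rigor. We state their conjecture in the setting above, where the integrals are defined.

\begin{Conj}[Dimofte--Gukov--Lenells--Zagier]\label{Conj:DGLZ}
Let $\g$ be semisimple and let $b$ be a rational multiple of the Killing form. Then $S^\an_{n+1}$ is an algebraic number for every $n\ge1$. If $M$ is hyperbolic, $\g=\mathfrak{sl}_2(\CC)$, and $E$ is the adjoint bundle of the holonomy, then $S^\an_{n+1}$ belongs to the trace field of $M$.
\end{Conj}

The corresponding fact at one loop is known. The complex valued analytic torsion is algebraic because it can be expressed through the combinatorial torsion. A weak form of this equality was proved by Braverman and Kappeler \cite{BK}, and the equality itself by Su and Zhang \cite{SZ} and, up to sign, by Burghelea and Haller \cite{BH}. We prove an equality of the same kind at every loop order.

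\subsection{The combinatorial loop invariants}
We say that $E$ is \emph{defined over} a subfield $\KK\subset\CC$ if the monodromy preserves a $\KK$-form $\g_\KK$ of the pair $(\g,b)$. Each embedding $\sigma:\KK\to\CC$ then gives another flat bundle $E^\sigma$ satisfying \eqref{E:acyclic}. The choice $\KK=\CC$ is always allowed.

In Section~\ref{S:comb} we replace the Green's kernel by a \v Cech 2-cocycle with coefficients in $\KK$. The \emph{combinatorial loop invariant} $S^\comb_{n+1}$ is a finite sum of contractions of the values of this cocycle with the structure constants of $\g_\KK$. One cocycle serves for all $n$.

\subsection{The comparison theorem}
Our main result identifies the two constructions.

\begin{Thm}\label{T:main}
For every $n\ge1$ and all choices made in Sections~\ref{S:an} and \ref{S:comb},
\[
   S^\an_{n+1}\ =\ S^\comb_{n+1}.
\]
The common value depends only on $M$, $E$, $b$, and the homotopy class of $s$.
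\end{Thm}

We denote this value by $S_{n+1}(E)$. Section~\ref{S:proof} contains the proof, and the consequences listed below are derived in Section~\ref{S:prop}.

\subsection{Arithmetic properties of the loop invariants}
Let $c\in\g\otimes\g$ be the tensor inverse to $b$, and let $\mu(u,v,w)=b([u,v],w)$. We view $c$ and $\mu$ as parallel tensors on $E$. The first is symmetric and the second is alternating.

\begin{Thm}\label{T:arith}
Suppose that $E$ is defined over $\KK$, and let $n\ge1$.

(i) We have $S_{n+1}(E)\in\KK$, and $S_{n+1}(E^\sigma)=\sigma\big(S_{n+1}(E)\big)$ for every embedding $\sigma:\KK\to\CC$.

(ii) Let $R$ be a Dedekind domain with fraction field $\KK$. Let $\g_R\subset\g_\KK$ be a monodromy invariant lattice such that $\mu$ is $R$-valued on $\g_R$ and $c\in\g_R\otimes\g_R$. Denote the corresponding local system by $E_R$. If $q\in R\setminus\{0\}$ annihilates $H^\bullet(M,E_R)$, then
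\[
   (3n)!\,(2q)^{3n}\,S_{n+1}(E)\ \in\ R .
\]
\end{Thm}

When $\KK$ is a number field, a lattice as in (ii) exists after inverting one integer in the ring of integers of $\KK$.

\begin{Cor}\label{C:DGLZ}
Conjecture~\ref{Conj:DGLZ} is true. For a closed hyperbolic manifold the loop invariants of the holonomy lie in the invariant trace field.
\end{Cor}

In particular, the Axelrod--Singer invariants of every non-degenerate flat $SU(2)$-connection are algebraic, in the present normalization of $\hbar$.

\subsection{Growth of the loop invariants}
The perturbation series is expected to be resurgent, cf.\ \cite{Ga,GMP}. This presupposes that its Borel transform converges near the origin. Garoufalidis and L\^e \cite{GL} proved such convergence for the Le--Murakami--Ohtsuki invariant of a homology sphere, which corresponds to the trivial connection. We obtain it for the Feynman series of every non-degenerate connection.

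\begin{Thm}\label{T:growth}
There is a constant $C=C(M,s,E,b)$ such that $|S_{n+1}(E)|\le C^n\,n!$ for all $n\ge1$.
\end{Thm}

\subsection{The method of the proof}
The plan resembles that of the one-loop comparison theorem of Braverman and Kappeler \cite[\S4]{BK}. Their invariant does not change when the chirality operator is deformed. They make room for a useful deformation by taking two copies of the bundle, and they rotate the chirality operator until the invariant can be evaluated by finite dimensional linear algebra.

Proposition~\ref{P:variation} is the corresponding invariance statement for all loop orders. To make room we take $3n$ copies of the propagator and deform them independently. A single propagator is not in general position with respect to itself, but the copies can be put in general position, and then each Feynman integral becomes a finite sum. The original rotation of \cite{BK} also has a meaning here. It joins the gauge of Bar-Natan and Witten to a holomorphic gauge, and gives holomorphic factorization to all orders.

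\begin{Cor}\label{C:factor}
Let $\g$ be semisimple with Killing form $b$. The loop invariants of the underlying real bundle of $E$, computed in the Bar-Natan--Witten gauge, are equal to $2\operatorname{Re}S_{n+1}(E)$.
\end{Cor}

\subsection{Earlier work}
The use of Stokes' formula on compactified configuration spaces is due to Axelrod--Singer \cite{AS2} and Kontsevich \cite{Ko}. General propagators for acyclic local systems were studied by Bott--Cattaneo \cite{BC}, Cattaneo--Shimizu \cite{CSh}, and Kodani--Liu \cite{KL}. Proposition~\ref{P:variation} is a version of their invariance results, and we include a proof in the form we need.

For the trivial connection on a rational homology sphere, rationality follows from the work of Kuperberg and Thurston \cite{KT}; see Lescop \cite{Le}. The device of placing different propagators on different edges and counting intersection points is used in \cite{Le} and in the Morse homotopy of Fukaya \cite{Fu} and Watanabe \cite{Wa}. For non-trivial flat connections, counting formulas at two loops appear in \cite{Fu} and in Shimizu \cite{Sh}. These works make Theorem~\ref{T:arith}(i) plausible, but we know of no earlier proof beyond two loops. The bounds in Theorems~\ref{T:arith}(ii) and \ref{T:growth} come from two features of our cocycle: it is integral, and it lives on a semialgebraic cover.

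\begin{Rem}
We do not treat degenerate connections or manifolds with boundary. For cusped hyperbolic manifolds, Dimofte and Garoufalidis \cite{DG} defined a series from an ideal triangulation, whose coefficients are algebraic by construction. Its topological invariance is proved in \cite{GSW}, and its one-loop term is identified with the torsion in \cite{MW}. We make no claim about the relation between that series and Feynman integrals.
\end{Rem}

\section{The Analytic Loop Invariants}\label{S:an}

This section defines $S^\an_{n+1}$. We first describe a class of 2-forms for which the Feynman integrals make sense, and then check that the Green's kernels belong to it.

\subsection{Configuration spaces}\label{SS:conf}
Let $C_m$ be the compactification, constructed in \cite[\S5]{AS2}, of the space of $m$ distinct ordered points of $M$. It is a compact oriented manifold with corners on which the symmetric group acts. The projections $p_v:C_m\to M$ and $p_{vw}:C_m\to C_2$ are smooth.

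The space $C_2$ is the real blow-up of $M\times M$ along the diagonal. Its boundary is the bundle $\pi:SM\to M$ of tangent rays. The exchange $T$ of the two points acts on $SM$ as the antipodal map.

The open faces of codimension one of $C_m$ correspond to the subsets $B\subset\{1,\dots,m\}$ with $|B|\ge2$. On such a face the points of $B$ have collided at some $x\in M$. The face fibers over the space of $m-|B|+1$ distinct points. Its fiber $Q_B(T_xM)$ is the space of injective maps $B\to T_xM$ modulo translations and dilations; it has dimension $3|B|-4$ and a similar compactification. If $v,w\in B$, then $p_{vw}$ is the direction of $x_v-x_w$. All other projections factor through the base.

\subsection{Angular forms}
The normalized area form of $S^2$ has a unique closed $SO(3)$-equivariant extension of degree 2. Given a metric connection $A$ on an oriented Euclidean bundle of rank 3, the Chern--Weil homomorphism turns this extension into a closed 2-form $\eta_A$ on the sphere bundle, cf.\ \cite{BC} and \cite[Ch.~7]{BGV}. The form $\eta_A$ changes sign under the antipodal map. At a point where the connection form vanishes, it is the sum of the area form of the fiber and of terms containing only differentials from the base. For the Levi-Civita connection of a metric $g$ we write $\eta_g$.

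\subsection{Propagators}
Let $F=E\boxtimes E$. We use the same letter for its pull-back to $C_2$ and for its restriction to the diagonal. The involution $T$ lifts to $F$ by exchanging the factors.

\begin{Def}
A \emph{propagator} is a $\n$-closed form $\omega\in\Omega^2(C_2,F)$ whose pull-back to the boundary is
\begin{equation}\label{E:boundary}
   \omega|_{SM}\ =\ \eta\cdot c\ +\ \pi^*\xi,\qquad \xi\in\Omega^2(M,F),
\end{equation}
where $\eta$ is a closed scalar 2-form with integral $1$ over the fibers. It is a \emph{$g$-propagator} if $\eta=\eta_g$. It is an \emph{$s$-propagator} if $\eta$ is pulled back from $S^2$ by the map $SM\to S^2$ which the framing induces.
\end{Def}

We call a form $\omega$ \emph{odd} if $T^*\omega=-\omega$. The odd part $\frac12(\omega-T^*\omega)$ of a $g$-propagator or an $s$-propagator is a propagator of the same type.

\subsection{Feynman integrals}\label{SS:feynman}
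Fix $n\ge1$. A bijection
\[
   D:\ \{1,\dots,3n\}\times\{1,2\}\ \longrightarrow\ \{1,\dots,2n\}\times\{1,2,3\}
\]
describes a trivalent graph: the edge $e$ runs from $v$ to $w$ if $D(e,1)=(v,\cdot)$ and $D(e,2)=(w,\cdot)$. If $v=w$ the edge is a \emph{tadpole}. We call $D$ a \emph{diagram} if this graph is connected. Both sets are ordered lexicographically, so that $\sgn D$ is defined.

Put $p_e=p_{vw}:C_{2n}\to C_2$ if $v\neq w$, and $p_e=p_v:C_{2n}\to M$ for a tadpole. Given $x\in C_{2n}$ and tensors $m_e\in F_{p_e(x)}$, insert the $j$-th factor of $m_e$ into the slot $D(e,j)$ of $\mu^{\otimes 2n}$ and multiply by $\sgn D$. We denote the resulting number by $\langle m_1,\dots,m_{3n}\rangle_D$.

For a propagator $\omega$ let $\omega[e]=p_e^*\omega$ if $e$ is not a tadpole, and $\omega[e]=p_e^*\xi$ otherwise. For propagators $\omega_1,\dots,\omega_{3n}$ set
\begin{align}
   W_D(\omega_1,\dots,\omega_{3n})\ &=\ \int_{C_{2n}}\big\langle\,\omega_1[1],\dots,\omega_{3n}[3n]\,\big\rangle_D,\label{E:W}\\
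   I_n(\omega_1,\dots,\omega_{3n})\ &=\ \frac1{N_n}\sum_D W_D(\omega_1,\dots,\omega_{3n}),\qquad
   N_n=(2n)!\,6^{2n}\,(3n)!\,2^{3n}.\label{E:I}
\end{align}
We write $I_n(\omega)=I_n(\omega,\dots,\omega)$. Since $\mu$ is alternating, a tadpole sees only the $\Lambda^2E$-component of $\xi$, and this component is a linear function of $\omega$. So $I_n$ is multilinear. The following properties follow from the signs in the definition.

\begin{enumerate}
\item[(a)] The group $G_n=\mathfrak S_3\wr\mathfrak S_{2n}$, of order $(2n)!\,6^{2n}$, acts freely on diagrams by relabeling vertices and slots, and it preserves $W_D$. Indeed, exchanging two slots changes the signs of $D$ and of $\mu$. Exchanging two vertices changes the sign of $D$ and the orientation of $C_{2n}$.
\item[(b)] $I_n$ is symmetric in its arguments, as one sees by relabeling the edges.
\item[(c)] $I_n$ depends only on the odd parts of its arguments. Indeed, reversing the edge $e$ has the same effect on $W_D$ as replacing $\omega_e$ by $-T^*\omega_e$.
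\end{enumerate}

\subsection{Gauges and chirality operators}\label{SS:gauge}
Let $g$ be a Riemannian metric. The chirality operator $\Gamma$ equals $*$ on forms of degree $1,2$ and $-*$ on forms of degree $0,3$. Thus $\Gamma^2=1$ and $\Gamma d\,\Gamma=d^*$. A \emph{gauge} consists of $g$ and a second connection $\n'$ on $E$. Set
\[
   \delta\ =\ \Gamma\,\n'\,\Gamma,\qquad \Delta\ =\ \n\delta+\delta\n .
\]
If $\n'=\n$, then $\Delta$ is the square of the odd signature operator $\Gamma\n+\n\Gamma$. If $\n'$ is dual to $\n$ with respect to a Hermitian metric, then $\Delta$ is the Hodge Laplacian. If $\theta$ is a smooth involution of $E$, then replacing $\Gamma$ by the chirality operator $\Gamma\theta$ in the odd signature operator amounts to taking $\n'=\theta\n\theta$. The gauge of \cite{BW} is obtained when $\theta$ is a Cartan involution.

The operator $\Delta$ is of Laplace type and commutes with $\n$. It need not be invertible. Let $\Pi$ be the spectral projection onto its generalized kernel. Let $G$ be the inverse of $\Delta$ on $\ker\Pi$, extended by zero to $\operatorname{im}\Pi$. The finite dimensional complex $\operatorname{im}\Pi$ is a direct summand of $\Omega^\bullet(M,E)$, so by \eqref{E:acyclic} it has a contraction $k$. Then
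\begin{equation}\label{E:K}
   K\ =\ \delta G+k\Pi\qquad\text{satisfies}\qquad \n K+K\n=1 .
\end{equation}
We define the kernel $\mathbf k_A$ of an operator $A$ by
\[
   (A\alpha)(x)\ =\ (-1)^{\deg\alpha+1}\int_{y\in M}b\big(\mathbf k_A(x,y)\wedge\alpha(y)\big),
\]
where $b$ is applied in $E_y$ and the differentials $dx$ are written on the left. In local coordinates the identity has the kernel $\delta_0(z)\,dz_1dz_2dz_3\cdot c$, where $z=x-y$ and $\delta_0$ is the Dirac mass. The current $\n\mathbf k_K$ is the kernel of $\n K+K\n$.

\begin{Prop}\label{P:green}
The kernel $\mathbf k_K$ extends from the complement of the diagonal to a $g$-propagator.
\end{Prop}

The unitary case is treated in \cite[\S4]{AS2}.

\begin{proof}
Off the diagonal, $P=\mathbf k_K$ is smooth, and it is closed by \eqref{E:K}. Near a point of the diagonal we trivialize $E$ by $\n$-parallel sections.

Write $\n'=\n+\psi$. Up to a term of order zero, $\Delta$ is the Bochner Laplacian of the tensor product of the Levi-Civita connection with $\n+\psi/2$. Let $r$ denote the distance from $x$ to $y$. By Hadamard's construction in dimension three, cf.\ \cite[\S17.4]{Ho} and \cite[Ch.~2]{BGV}, the kernel of the parametrix $G$ has the form $r^{-1}U+V$. Here $U$ and $V$ are smooth, and $4\pi U$ equals, up to $O(r^2)$, the parallel transport of this connection along the shortest geodesic.

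Choose an orthonormal frame $e_i$ and use the coordinates $(y,z)$, where $x=\exp_y(\sum z_ie_i)$. Then $r=|z|$, and $r\operatorname{grad}_xr$ is the Euler field $X=\sum z_i\partial_{z_i}$. Hence
\begin{equation}\label{E:P}
   P\ =\ r^{-3}\iota_XU\ +\ r^{-1}\delta_xU\ +\ V',\qquad V'\ \text{smooth}.
\end{equation}
Give $z$ and $dz$ weight $1$, and give $y$ and $dy$ weight $0$. By Taylor's formula, $P=P_{-2}+P_{-1}+P_0+P_+$. Here $P_j$ is homogeneous of weight $j$, and $P_+$ is a combination, with smooth coefficients, of homogeneous forms of positive integer weight. In polar coordinates one sees that $P_+$ is smooth on $C_2$ and pulls back to zero on $SM$. Rescaling $z$ in the equation $dP=0$ shows that each $P_j$ is closed.

By \eqref{E:P}, $\iota_XP=r^{-1}\iota_X\delta_xU+\iota_XV'$ has no terms of negative weight. So for $j<0$ we have $\iota_XP_j=0$, and Cartan's formula gives $jP_j=d\iota_XP_j=0$. Let $\sum\gamma_{il}(y)\,dz_i\,dy_l$ be the $dz\,dy$-part of $\delta_xU$ at $z=0$. Then
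\[
   \iota_XP_0\ =\ r^{-1}\sum z_i\,\gamma_{il}(y)\,dy_l .
\]
This form is closed, again by Cartan's formula. Its coefficients are therefore independent of $z$, which forces $\gamma_{il}=0$. Thus $\iota_XP_0=0$, and $P_0$ is pulled back from $SM$. We conclude that $P$ is smooth on $C_2$ with boundary value $P_0$.

To compute $P_0$ over a given point, use normal coordinates centered there and a frame parallel along the radial geodesics. Then $x-y-z$ vanishes to third order at the origin. So over $y=0$ we have
\[
   4\pi U\ =\ \big(c+O(r)\big)\,dz_1dz_2dz_3\ +\ O(r^2).
\]
Since $\gamma_{il}=0$, the only term of weight zero in \eqref{E:P} which contains some $dz_i$ is $(4\pi r^3)^{-1}\iota_X(dz_1dz_2dz_3)\cdot c$. This is $c$ times the normalized area form. Hence $P_0-\eta_g\,c$ is horizontal. It is also closed, and so it is pulled back from $M$.
\end{proof}

\subsection{The metric anomaly}
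Let $A_1$ be the Levi-Civita connection of $g$. Let $A_0$ be the flat connection for which the Gram--Schmidt orthonormalization of $s$ is parallel. The family $(1-t)A_0+tA_1$ defines a connection $\tilde A$ over $[0,1]\times M$. Put
\begin{equation}\label{E:CS}
   \CS(g,s)\ =\ \int_{[0,1]\times M}p_1(\tilde A),
\end{equation}
where $p_1(\tilde A)$ is the Pontrjagin form.

\begin{Def}
The \emph{analytic loop invariant} is
\[
   S^\an_{n+1}\ =\ I_n(\mathbf k_K)\ -\ \beta_n\,\CS(g,s),
\]
where $\beta_n=\beta_n(\g,b)$ is the anomaly constant of Proposition~\ref{P:variation}(ii).
\end{Def}

For a unitary connection and $\n'=\n$ this is the invariant of \cite{AS2}, up to the normalization of $\hbar$. Replacing $b$ by $\lambda b$ multiplies it by $\lambda^{-n}$.

\section{The Combinatorial Loop Invariants}\label{S:comb}

Throughout this section $E$ is defined over $\KK$, and $R$, $\g_R$, $q$ are as in Theorem~\ref{T:arith}(ii). We allow $R=\KK$ and $q=1$.

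\subsection{Cubical covers}\label{SS:covers}
Let $\mathbf f=(f_1,\dots,f_N)$ be smooth real functions on a compact manifold $Y$, possibly with boundary. For $\eps\in\{0,1\}^N$ let
\[
   U_\eps\ =\ \big\{\,y\in Y:\ f_i(y)>-1\ \text{if}\ \eps_i=1,\quad f_i(y)<1\ \text{if}\ \eps_i=0\,\big\}.
\]
These sets form an open cover $\calU(\mathbf f)$. Enlarging the family refines the cover, and the refinement map forgets the new coordinates of $\eps$.

Suppose that $Y$ lies in a Euclidean space. If $\mathbf f$ contains the functions $Ly_j-l$ for all coordinates $y_j$ and all integers $l$ with $|l|\le L\max_Y|y_j|+1$, then each $U_\eps$ has diameter $O(1/L)$. So any cubical cover can be made arbitrarily fine by adding affine functions.

We only use covers so fine that the local systems under consideration are trivial on neighborhoods of the closed stars. These systems then descend to the nerve. By a \emph{cochain} we mean an alternating cochain of the nerve; its values are parallel sections. Every cohomology class of $Y$ is represented on a fine enough cover. A cocycle which represents zero becomes a coboundary after refinement.

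\subsection{A semialgebraic model}
By Nash's theorem \cite{Na}, we may assume that $M$ is a smooth semialgebraic submanifold of some $\RR^\ell$. After a small homotopy, $s$ is the restriction to $TM$ of a matrix $s(x):\RR^\ell\to\RR^3$ with polynomial entries. The smooth functions
\[
   x,\qquad y,\qquad \varrho=|x-y|,\qquad u=(x-y)/\varrho
\]
realize $C_2$ as a compact semialgebraic set. The map
\[
   \hat s\ =\ \frac{s(x)u}{\big(|s(x)u|^2+\varrho^2\big)^{1/2}}\ :\ C_2\ \longrightarrow\ \RR^3
\]
is smooth and semialgebraic. On the boundary it is the map $SM\to S^2$ induced by the framing.

\begin{Lem}\label{L:cocycle}
There exist families $\mathbf f'$ and $\mathbf f''$ of affine functions on $\RR^\ell$ and $\RR^3$, a family $\mathbf f=(f_1,\dots,f_N)$ of smooth semialgebraic functions on $C_2$ which begins with $\mathbf f'(x),\,\mathbf f''(\hat s)$, and the following 2-cocycles:
\begin{itemize}
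\item an integer cocycle $\nu$ of degree one on the cover $\calU(\mathbf f'')$ of $S^2$;
\item a cocycle $a'$ with values in $q^{-1}F_R$ on the cover $\calU(\mathbf f')$ of $M$;
\item a cocycle $a$ with values in $q^{-1}F_R$ on the cover $\calU(\mathbf f)$ of $C_2$.
\end{itemize}
On the cover of $SM$ induced by $\calU(\mathbf f)$ they satisfy the equality of cochains
\begin{equation}\label{E:cocycle}
   a|_{SM}\ =\ \hat s^*\nu\cdot c\ +\ \pi^*a' .
\end{equation}
\end{Lem}

\begin{proof}
A bounded complex of projective modules over a Dedekind domain is homotopy equivalent to a direct sum of resolutions of its cohomology modules. So multiplication by $q$ is null-homotopic on the cellular cochains of $M$ with coefficients in $E_R$. The same then holds for the tensor square of this complex. Thus $q$ annihilates $H^\bullet(M\times M,F_R)$.

The space $M\times M$ is the union of $C_2$ and the mapping cylinder of $\pi$. The Mayer--Vietoris sequence contains
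\[
   H^2(C_2,F_R)\oplus H^2(M,F_R)\ \longrightarrow\ H^2(SM,F_R)\ \longrightarrow\ H^3(M\times M,F_R).
\]
Hence $q\,\hat s^*[\nu]\cdot c$ comes from the group on the left. After division by $q$ we obtain classes $[a]$ and $[a']$ which satisfy \eqref{E:cocycle} in cohomology.

Choose $\mathbf f'$, $\mathbf f''$ and representatives $a'$, $\nu$. Complete $\mathbf f'(x),\mathbf f''(\hat s)$ to $\mathbf f$ by so many affine functions of $(x,y,\varrho,u)$ that $[a]$ has a representative for which the two sides of \eqref{E:cocycle} differ by the coboundary of a 1-cochain. The nerve of the cover of $SM$ is a subcomplex of the nerve of $\calU(\mathbf f)$. Extend the 1-cochain by zero, and correct $a$ by its coboundary.
\end{proof}

None of these data depends on $n$.

\subsection{Walls and weights}\label{SS:weights}
Let $t\in(-\frac12,\frac12)^N$. We call the sets $\{f_i=t_i\}$ \emph{walls}. Suppose that $p\in C_2$ lies on exactly two walls, with indices $i<j$. For $\alpha,\beta\in\{0,1\}$ define $[\alpha\beta]\in\{0,1\}^N$ as follows. Its $i$-th coordinate is $\alpha$ and its $j$-th coordinate is $\beta$. For $l\ne i,j$ its $l$-th coordinate is $1$ exactly when $f_l(p)>t_l$. The four sets $U_{[\alpha\beta]}$ contain $p$. The \emph{weight} of $p$ is
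\begin{equation}\label{E:weight}
   m_t(p)\ =\ a_{[00][10][11]}(p)\ +\ a_{[00][11][01]}(p)\ \in\ q^{-1}(F_R)_p .
\end{equation}
For $p\in M$ we define $m_t(p)$ in the same way, using $\mathbf f'$, $a'$, and the corresponding initial coordinates of $t$.

\subsection{Crossings}\label{SS:crossings}
Fix $n$ and choose a separate vector $t^e\in(-\frac12,\frac12)^N$ for each $e=1,\dots,3n$. Given a diagram $D$, consider the functions $f_{e,i}=f_i\circ p_e$ on $C_{2n}$. For a tadpole we use only the functions from $\mathbf f'$.

We require that, for every $D$ and every set $J$ of pairs $(e,i)$, the point $(t^e_i)_{(e,i)\in J}$ be a regular value of the restriction of $(f_{e,i})_{(e,i)\in J}$ to each stratum of $C_{2n}$. By Sard's theorem almost every choice has this property. Since $\dim C_{2n}=6n$, at most $6n$ of the equations $f_{e,i}=t^e_i$ hold at any point. The points where $6n$ of them hold are finite in number and lie in the interior. Near each such point the corresponding $6n$ functions are local coordinates.

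We call such a point $x$ a \emph{crossing} of $D$ if exactly two of the equations belong to each edge. Order these coordinates lexicographically, and let $\sgn x=\pm1$ compare the orientation they define with that of $M^{2n}$.

\begin{Def}
The \emph{combinatorial loop invariant} is
\begin{equation}\label{E:comb}
   S^\comb_{n+1}\ =\ \frac1{N_n}\sum_DW_D^\comb,\qquad
   W_D^\comb\ =\ \sum_{x}\sgn x\cdot\Big\langle\,\big(m_{t^e}(p_e(x))\big)_{e=1}^{3n}\,\Big\rangle_D,
\end{equation}
where $x$ runs over the crossings of $D$.
\end{Def}

\section{Proof of the Comparison Theorem}\label{S:proof}

We first determine how $I_n$ behaves under deformations of the propagator. Then we construct $3n$ propagators for which the integral \eqref{E:W} reduces to the sum in \eqref{E:comb}.

\subsection{Deformation of a propagator}\label{SS:deform}
Let $\mathcal A^\bullet\subset\Omega^\bullet(C_2,F)$ consist of the forms whose boundary value is pulled back from $M$. Both $\mathcal A^\bullet$ and $\Omega^\bullet(M\times M,F)$ map onto $\Omega^\bullet(M,F)$. The kernels compute the cohomology of $C_2$ relative to its boundary and of $M\times M$ relative to the diagonal, and these agree by excision. By the five lemma, the K\"unneth formula and \eqref{E:acyclic}, the complex $\mathcal A^\bullet$ is acyclic. So is its odd part.

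Let $\omega_0,\omega_1$ be odd propagators with forms $\eta_0,\eta_1$ in \eqref{E:boundary}. Let $\tilde\eta$ be a closed odd 2-form on $[0,1]\times SM$ which restricts to $\eta_0$ and $\eta_1$ at the ends. We claim that there is a closed odd 2-form $\tilde\omega$ on $[0,1]\times C_2$ which restricts to $\omega_0$ and $\omega_1$ at the ends and satisfies
\begin{equation}\label{E:family}
   \tilde\omega|_{[0,1]\times SM}\ =\ \tilde\eta\cdot c+\pi^*\tilde\xi
\end{equation}
for some 2-form $\tilde\xi$ on $[0,1]\times M$.

Indeed, integration along the interval gives $\tilde\eta=\eta_0+d\zeta$, where $\zeta$ is odd and vanishes at $t=0$. Extend $\zeta\cdot c$ to an odd 1-form $Z$ on $[0,1]\times C_2$ which vanishes at $t=0$. The form $\omega_1-\omega_0-\n(Z|_{t=1})$ is closed and odd, and it lies in $\mathcal A^2$. So it equals $\n\alpha$ for an odd $\alpha\in\mathcal A^1$. Then $\tilde\omega=\omega_0+\n(Z+t\alpha)$ has the required properties.

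A similar argument shows that every closed odd $\eta$ with fiber integral $1$ belongs to an odd propagator. Extend $\eta\cdot c$ to an odd 2-form $w$ on $C_2$. Then $\n w\in\mathcal A^3$, so $\n w=\n\alpha$ for an odd $\alpha\in\mathcal A^2$, and $w-\alpha$ is such a propagator.

\begin{Prop}\label{P:variation}
(i) The function $I_n(\omega)$ has the same value for all $s$-propagators $\omega$. This value, denoted by $S_{n+1}$, does not change under homotopies of $s$.

(ii) There is a constant $\beta_n$, depending only on $n$ and $(\g,b)$, such that for every metric $g$ and every $g$-propagator $\omega$
\[
   I_n(\omega)\ =\ S_{n+1}+\beta_n\,\CS(g,s).
\]
\end{Prop}

\begin{proof}
By property (c) of Subsection~\ref{SS:feynman} we may assume that all propagators are odd.

For (i), let $\omega_0,\omega_1$ be propagators for two homotopic framings. The corresponding odd forms on $S^2$ have the same integral, so they are the ends of a closed odd form on $[0,1]\times S^2$. Let $\tilde\eta$ be its pull-back by the homotopy of framings.

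For (ii), let $\omega_1=\omega$ and $\tilde\eta=\eta_{\tilde A}$, with $\tilde A$ as in \eqref{E:CS}. Let $\omega_0$ be an odd propagator with $\eta_0=\eta_{A_0}$. It is a propagator for the orthonormalized framing, which is homotopic to $s$.

In both cases take $\tilde\omega$ as in \eqref{E:family}. The integrand of \eqref{E:W} formed from $\tilde\omega$ is closed on $[0,1]\times C_{2n}$, since $\mu$ is parallel. By Stokes' formula, $I_n(\omega_1)-I_n(\omega_0)$ is a sum of integrals over the products of $[0,1]$ with the faces of Subsection~\ref{SS:conf}.

On the face $B$, an edge which joins two distinct vertices of $B$ carries the form \eqref{E:family}. Expand the product, and let $J$ be the set of edges which carry $\tilde\eta\cdot c$. All other factors come from the base of the face. So the term indexed by $(D,B,J)$ contains as a factor the fiber integral
\[
   \kappa_J\ =\ \int_{Q_B}\ \prod_{e\in J}p_e^*\tilde\eta .
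\]
This is a form of degree $2|J|-3|B|+4$ on $[0,1]\times M$. We distinguish four cases according to the graph with vertices $B$ and edges $J$. The first is Kontsevich's argument \cite{Ko}.

\smallskip
\emph{Case 1: $|B|\ge3$, and some vertex $v$ has valence at most two.} Suppose first that all edges at $v$, possibly none, lead to a single vertex $w\ne v$. The motion of $x_v$ along the ray from $x_w$ defines a vector field on $Q_B$. It has no zeros because $|B|\ge3$, and it preserves the directions of all edges of $J$. Hence $\kappa_J=0$.

Otherwise $v$ has two edges, leading to distinct vertices $w,w'$. The involution $x_v\mapsto x_w+x_{w'}-x_v$ is defined on $Q_B$ outside a set of measure zero, and it reverses the orientation. It exchanges the directions of these two edges and reverses both, so it preserves the integrand. Again $\kappa_J=0$.

\smallskip
\emph{Case 2: $|B|=2$ and $|J|\in\{0,2\}$.} The form $\tilde\eta^{|J|}$ is invariant under the antipodal map of $Q_B=S^2$, which reverses the orientation. Hence $\kappa_J=0$.

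\smallskip
\emph{Case 3: $|B|=2$ and $J=\{e\}$.} Here $\kappa_J=\pm1$. Fix $B$, $e$, and the two slots which $e$ occupies. The group $\mathfrak S_4$ permutes the other four slots at the vertices of $B$, and so acts on the diagrams under consideration. This action does not change the graph obtained by contracting $e$. It also does not change the forms which the other edges carry on the base of the face. Indeed, an edge other than $e$ with both ends in $B$ carries $\tilde\xi$, whether or not it is a tadpole. Because of the factor $\sgn D$, the sum over an orbit contains the total antisymmetrization of $b([u_1,u_2],[u_3,u_4])$. This vanishes by the Jacobi identity.

\smallskip
\emph{Case 4: every vertex of $B$ has valence three.} Since $D$ is connected, $B$ contains all vertices and $J$ contains all edges. The term equals $\langle c,\dots,c\rangle_D\int_{[0,1]\times M}\kappa_J$, up to a universal sign, and $\kappa_J$ has degree $4$. In case (i), $\kappa_J$ is pulled back from $[0,1]$ and hence vanishes. In case (ii), $\kappa_J$ is the Chern--Weil form of the integral over $Q_B(\RR^3)$ of a product of equivariant forms. That integral is an invariant quadratic polynomial on $\mathfrak{so}(3)$. So $\kappa_J$ is $p_1(\tilde A)$ times a constant which depends only on $D$.

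\smallskip
Only Case 4 contributes. Summation over $D$ proves both statements.
\end{proof}

\subsection{Several copies of the propagator}
Let $\omega_1,\dots,\omega_{3n}$ be $s$-propagators. If $\sum\lambda_e=1$, then $\sum\lambda_e\omega_e$ is again an $s$-propagator. By Proposition~\ref{P:variation}(i) and homogeneity,
\[
   I_n\Big(\sum_e\lambda_e\omega_e\Big)\ =\ S_{n+1}\cdot\Big(\sum_e\lambda_e\Big)^{3n}
\]
as polynomials in the $\lambda_e$. Compare the coefficients of $\lambda_1\cdots\lambda_{3n}$ and use property (b) of Subsection~\ref{SS:feynman}. This gives
\begin{equation}\label{E:polar}
   I_n(\omega_1,\dots,\omega_{3n})\ =\ S_{n+1}.
\end{equation}
Propositions~\ref{P:green} and \ref{P:variation}(ii) give $S^\an_{n+1}=S_{n+1}$. Therefore \emph{it remains to find $s$-propagators $\omega_1,\dots,\omega_{3n}$ such that}
\begin{equation}\label{E:goal}
   W_D(\omega_1,\dots,\omega_{3n})\ =\ W_D^\comb\qquad\text{\emph{for all diagrams }}D .
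\end{equation}

\subsection{Propagators concentrated near the walls}
Let $t\in(-\frac12,\frac12)^N$ and $0<\tau<\frac14$. Choose smooth non-decreasing functions $h_i$ which equal $0$ on $(-\infty,t_i-\tau]$ and $1$ on $[t_i+\tau,\infty)$. Put $\chi_i=h_i\circ f_i$ and
\[
   \phi_\eps\ =\ \prod_{\eps_i=1}\chi_i\ \prod_{\eps_i=0}(1-\chi_i).
\]
The functions $\phi_\eps$ form a partition of unity subordinate to $\calU(\mathbf f)$. For a $j$-cochain $\alpha$ set
\[
   L(\alpha)\ =\ \sum_{\eps^0,\dots,\eps^j}\alpha_{\eps^0\cdots\eps^j}\ \phi_{\eps^0}\,d\phi_{\eps^1}\cdots d\phi_{\eps^j}.
\]
This is the pull-back of the Whitney form of $\alpha$ by the map to the nerve with barycentric coordinates $\phi_\eps$. Recall from \cite{Wh} that passing to Whitney forms commutes with the differentials, and that the integral of the Whitney form over a simplex is the value of the cochain.

Define $L$ on $M$ and $S^2$ in the same way, with the families $\mathbf f'$, $\mathbf f''$ and the same functions $h_i$. If we sum $\phi_\eps$ over some of the coordinates of $\eps$, we get the partition of unity of the remaining functions. So $L$ commutes with the pull-backs in \eqref{E:cocycle}, and
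\[
   L(a)|_{SM}\ =\ \hat s^*L(\nu)\cdot c\ +\ \pi^*L(a'),\qquad \int_{S^2}L(\nu)=1 .
\]
Thus $L(a)$ is an $s$-propagator with $\xi=L(a')$.

Consider a connected region on which $|f_i-t_i|\le\tau$ and $|f_j-t_j|\le\tau$, where $i<j$, while $|f_l-t_l|>\tau$ for all other $l$. There $L(a)$ is the pull-back by $(\chi_i,\chi_j)$ of a 2-form on the square $[0,1]^2$. The square is mapped into the simplex of the nerve spanned by the four vertices $[\alpha\beta]$ of Subsection~\ref{SS:weights}. Its boundary runs along the edge path
\[
   [00]\ \to\ [10]\ \to\ [11]\ \to\ [01]\ \to\ [00].
\]
Since $a$ is a cocycle, Stokes' formula shows that \emph{the integral over the square is the weight \eqref{E:weight}}. The same holds for $L(a')$.

\subsection{Proof of Theorem~\ref{T:main}}
Let $\omega_e$ be the propagator $L(a)$ constructed with the vector $t^e$ of Subsection~\ref{SS:crossings}. We show that \eqref{E:goal} holds when $\tau$ is small.

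Fix $D$. Every non-zero term of the integrand of \eqref{E:W} contains the differentials of $6n$ functions $\chi_{e,i}=\chi_i\circ p_e$ with distinct indices $(e,i)$. So the integrand is supported in the set $Y_\tau$ where at least $6n$ of the inequalities $|f_{e,i}-t^e_i|\le\tau$ hold. As $\tau\to0$, the compact sets $Y_\tau$ decrease to the finite set where $6n$ of the equations $f_{e,i}=t_i^e$ hold. Near a point of this set the corresponding functions are coordinates, and every other $f_{e,i}$ stays away from $t^e_i$. Hence, for small $\tau$, the set $Y_\tau$ is a disjoint union of coordinate cubes centered at these points. On each cube the remaining functions $\chi_{e,i}$ are constant.

On such a cube, in parallel frames, the 2-form $\omega_e[e]$ involves only the coordinates which belong to the edge $e$. So the product vanishes unless each edge has two coordinates, that is, unless the center $x$ is a crossing. In that case the cube is a product of $3n$ squares. By Fubini's theorem and the previous subsection, the integral over the cube is
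\[
   \sgn x\cdot\Big\langle\,\big(m_{t^e}(p_e(x))\big)_{e=1}^{3n}\,\Big\rangle_D .
\]
There are finitely many diagrams, so one $\tau$ serves for all of them. This proves \eqref{E:goal}. By \eqref{E:polar}, $S^\comb_{n+1}=S_{n+1}=S^\an_{n+1}$. The last statement of the theorem is Proposition~\ref{P:variation}(i). \hfill$\square$

\section{Properties of the Loop Invariants}\label{S:prop}

We now read off the results announced in the introduction from Theorem~\ref{T:main} and formula \eqref{E:comb}.

\subsection{Field of definition and denominators: proof of Theorem~\ref{T:arith}}
Take $R=\KK$ in Section~\ref{S:comb}. The weights lie in $F_\KK$, and $\mu$ is $\KK$-valued on $E_\KK$. So every term of \eqref{E:comb} lies in $\KK$. For the bundle $E^\sigma$ we may use the same functions and walls, together with the cocycles $\sigma(a)$ and $\sigma(a')$. The crossings and their signs stay the same, and each term is replaced by its image under $\sigma$. This proves (i).

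In the situation of (ii) the weights lie in $q^{-1}F_R$. Hence $q^{3n}W^\comb_D\in R$. By \eqref{E:goal} and property (a) of Subsection~\ref{SS:feynman}, $W_D^\comb$ is constant on the orbits of the free action of $G_n$. Since $N_n=|G_n|\,(3n)!\,2^{3n}$, the number $(3n)!\,2^{3n}S_{n+1}$ is the sum of $W^\comb_D$ over a set of representatives of the orbits. This proves (ii). \hfill$\square$

\subsection{The arithmeticity conjecture: proof of Corollary~\ref{C:DGLZ}}
A Chevalley basis makes $(\g,b)$, the group $\Aut(\g)$, and the variety $\operatorname{Hom}(\pi_1(M),\Aut(\g))$ defined over $\QQ$. The Lie algebra of $\Aut(\g)$ is $\g$, and $H^1(M,E)=0$. By Weil's rigidity theorem \cite{We}, the conjugacy class of the monodromy is open in this variety. Points with algebraic coordinates are dense, so the class contains one. Since $\pi_1(M)$ is finitely generated, $E$ is defined over a number field, and Theorem~\ref{T:arith}(i) applies.

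Now let $M=\mathbb H^3/\Lambda$. Then $H^0(M,E)=0$, and $H^1(M,E)=0$ by the Calabi--Weil rigidity theorem. So \eqref{E:acyclic} holds by Poincar\'e duality. Lift $\Lambda$ to $SL_2(\CC)$, and let $\Lambda^{(2)}$ be the subgroup generated by the squares. The invariant trace field is $\KK=\QQ(\tr\Lambda^{(2)})$, a subfield of the trace field. The $\KK$-span of $\Lambda^{(2)}$ is a quaternion algebra over $\KK$, and it is a $\KK$-form of the algebra of $2\times2$ matrices \cite[Ch.~3]{MR}. Conjugation by $\Lambda$ preserves it, because $\Lambda^{(2)}$ is normal. Its elements of trace zero give a $\KK$-form of $(\mathfrak{sl}_2(\CC),b)$ which is invariant under the monodromy. Hence $S_{n+1}(E)\in\KK$. \hfill$\square$

\begin{Rem}
Suppose that this quaternion algebra is ramified at a real place $\sigma$. Then $E^\sigma$ is the complexification of a flat $\mathfrak{su}(2)$-bundle. By Theorem~\ref{T:arith}(i), the loop invariants of the hyperbolic structure are Galois conjugate to the Axelrod--Singer invariants of this unitary connection.
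\end{Rem}

\subsection{The number of crossings: proof of Theorem~\ref{T:growth}}
Take $R=\KK=\CC$ and fix the data of Lemma~\ref{L:cocycle}. The constants $c_1,c_2,\dots$ below depend on these data, but not on $n$, $D$, or the vectors $t^e$.

Fix a Hermitian metric on $E$. The cocycles $a$ and $a'$ have finitely many values, and each value is a bounded section. So the weights are uniformly bounded. In unitary frames, each term of $W_D^\comb$ is a sum of $(\dim\g)^{6n}$ products of $5n$ bounded numbers. Its absolute value is therefore at most $c_1^n$.

Next we count the crossings of $D$. There are at most $N^{6n}$ ways to select two walls for each edge. Fix such a selection. For an edge $e$ from $v$ to $w\ne v$, let $A_e\subset\RR^{2\ell}$ be the set of pairs of distinct points of $M$ which lie on the two selected walls. For a tadpole, let $A_e$ be the set of pairs $(x,x)$ with $x\in M$ on the two selected walls. Put
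\[
   Z\ =\ \big\{\,(x_1,\dots,x_{2n})\in\RR^{2n\ell}:\ (x_v,x_w)\in A_e\ \text{for every edge $e$ from $v$ to $w$}\,\big\}.
\]
Every crossing with this selection is an isolated point of $Z$. So it suffices to bound the number of connected components of $Z$.

Each $A_e$ belongs to one of finitely many semialgebraic families, parametrized by the positions of the two walls. Hence there is an integer $d$, independent of $n$, with the following property. Each $A_e$ is a union of at most $d$ sets, each of which is given by at most $d$ polynomial equations and strict inequalities of degree at most $d-2$. Replace every inequality $P>0$ by the equation $Pw^2=1$ in a new variable $w$. Then $Z$ is a union of at most $d^{3n}$ projections of real algebraic sets, each defined by equations of degree at most $d$ in at most $n(2\ell+3d)$ variables.

By Milnor's theorem \cite{Mi}, an algebraic subset of $\RR^k$ defined by equations of degree at most $d$ has at most $d(2d-1)^{k-1}$ connected components. A projection does not increase the number of components. Thus $D$ has at most $c_2^n$ crossings, and $|W^\comb_D|\le(c_1c_2)^n$.

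Finally, there are at most $(6n)!$ diagrams, and the multinomial formula gives $(6n)!\le3^{6n}\,(2n)!\,(3n)!\,n!$. Therefore
\[
   |S_{n+1}(E)|\ \le\ \frac{(6n)!}{(2n)!\,(3n)!}\,(c_1c_2)^n\ \le\ (3^6c_1c_2)^n\,n!\,.
\]
\hfill$\square$

\subsection{Rotation of the chirality operator: proof of Corollary~\ref{C:factor}}
The complexification of the real bundle underlying $E$ is $E\oplus\overline E$, with Killing form $b\oplus\bar b$. Choose a smooth family of Cartan involutions of the fibers of $E$. It identifies $\overline E$ with $E$ as a bundle with a bilinear form. Under this identification the flat connection becomes a direct sum $\tilde\n$ of two connections on $E\oplus E$, and the complexified Cartan involution exchanges the two summands.

Following \cite[\S4]{BK}, consider the chirality operators $\Gamma\theta_t$, where
\[
   \theta_t\ =\ \begin{pmatrix}\cos2t&\ \ \sin2t\\ \sin2t&-\cos2t\end{pmatrix},
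\]
and the corresponding gauges $\theta_t\tilde\n\theta_t$. For $t=\pi/4$ we obtain the Bar-Natan--Witten gauge. By Theorem~\ref{T:main} the analytic loop invariants do not depend on $t$.

For $t=0$ the second connection is $\tilde\n$ itself. So the contraction \eqref{E:K} can be taken to be the direct sum of a contraction for $E$ and its complex conjugate. The tensors $\mu$ and $c$ split in the same way. Since diagrams are connected, each $W_D$, and also $\beta_n$, is the sum of the contribution of $E$ and its complex conjugate. Hence the invariant equals $S_{n+1}(E)+\overline{S_{n+1}(E)}$. \hfill$\square$

\end{document}
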